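\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\allowdisplaybreaks[1]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Character sums below the Burgess range]{Character sums below the Burgess range for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, outside a set of moduli $q$ whose upper density tends to zero with $\delta$, every non-principal Dirichlet character modulo $q$ has power-saving cancellation on every interval of length at least $q^{1/4-\delta}$. We deduce this from an extension of Burgess's theorem in which the smooth part of the modulus affects the range only through the size of its largest factor.
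\end{abstract}

\maketitle


\section{Introduction}\label{sec_Intro}

Burgess \cite{Bu1, Bu2} showed that a non-principal Dirichlet character to a cubefree modulus $q$ has cancellation on every interval of length $q^{1/4+\varepsilon}$. The same is expected on intervals of length $q^{\varepsilon}$, and lowering the exponent $\frac14$ is a long-standing problem. Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR} formulate it, for real characters, as their Conjecture $C_n$, which asks for a power saving on all intervals of length $q^{1/n}$. Burgess's work gives $C_3$ and just fails to give $C_4$. For prime moduli, later refinements of his inequality concern the logarithmic factor (see for example \cite{FI, KSY}).

Shorter sums can be treated in two situations. The first is when the position of the interval is prescribed. For initial intervals, Hildebrand \cite{Hi} used multiplicativity to save an arbitrary constant factor slightly below the Burgess range, and the large sieve gives far more for almost all moduli. Konyagin and Shparlinski \cite{KS} consider other fixed starting points. These arguments do not apply to an arbitrary interval chosen after the character.

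The second is when all the prime factors of $q$ are small. Postnikov \cite{Po}, Gallagher \cite{Ga} and Iwaniec \cite{Iw} treated powerful moduli, and Graham and Ringrose \cite{GR} treated smooth squarefree moduli using Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. See \cite{Ch2, CGZ, Ir} for later developments. For sums of length $N$, this method tolerates one large factor of the modulus, but only up to size $N^2$. When $N \leq q^{1/4}$ it therefore misses every $q$ with a prime factor exceeding $q^{1/2}$, and such $q$ have density $\log 2$.

Our aim is to pass the exponent $\frac14$ for a typical modulus, for all characters and all intervals at once. We begin by combining the methods of Burgess and van der Corput, so as to remove a smooth factor from the modulus at a cost which depends only on the largest of its pieces. We then show that this is profitable as soon as $q$ has three small prime factors of comparable logarithmic size, even if the rest of $q$ is a single prime. Almost all integers have three such factors. In particular, the estimate of Conjecture $C_4$ holds, for characters of every order, outside a set of moduli of arbitrarily small upper density.

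Our results are stated in Section \ref{sec_Results}. Section \ref{sec_Prelim} collects what we need on complete character sums, the Cauchy--Schwarz inequality and the prime factors of a random integer. In Section \ref{sec_Burgess} we review Burgess's method and explain how we modify it. Section \ref{sec_Proofs} contains the proofs, and Section \ref{sec_cr} discusses the moduli which are left over.


\section{Statement of Results}\label{sec_Results}

For a Dirichlet character $\chi$ and integers $M$ and $N \geq 1$, put
\begin{equation*}
S_\chi(M,N) := \sum_{M < n \leq M+N} \chi(n).
\end{equation*}
We write $e(x) := e^{2\pi i x}$. Burgess's inequality is the following.

\begin{theorem}[Burgess \cite{Bu2}]\label{thm_Burgess}
Let $\chi$ be a non-principal character to a cubefree modulus $q$. For every integer $r \geq 1$ and every $\varepsilon>0$,
\begin{equation*}
S_\chi(M,N) \ll_{r,\varepsilon} N^{1-\frac1r} \, q^{\frac{r+1}{4r^2}+\varepsilon}.
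\end{equation*}
\end{theorem}

\noindent Whatever the value of $r$, this is weaker than the trivial bound when $N \leq q^{1/4}$. Our main result gives a power saving below that length.

\begin{theorem}\label{thm_Main}
There is an absolute constant $c>0$ with the following property. For each $0<\delta \leq \frac{1}{400}$ there is a set $\cE_\delta$ of positive integers, of upper density $O(\delta^c)$, such that
\begin{equation*}
S_\chi(M,N) \ll_\delta N q^{-10^{-8}\delta^2}
\end{equation*}
for all $q \notin \cE_\delta$, all non-principal characters $\chi$ modulo $q$, all $M$, and all $N \geq q^{1/4-\delta}$.

Consequently, if $\xi(q)$ is any positive function tending to zero, then for all $q$ in a set of density one we have $|S_\chi(M,N)| \leq N q^{-\xi(q)}$ for all non-principal $\chi$ modulo $q$, all $M$, and all $N \geq q^{1/4-\xi(q)}$.
\end{theorem}

\noindent For the same moduli we can improve the bound $q^{1/4+\varepsilon}$ which Burgess's inequality gives for the largest gap between power residues.

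\begin{cor}\label{cor_Gaps}
Fix an integer $s \geq 2$ and $0<\delta \leq \frac1{400}$. As $q \to \infty$ outside $\cE_\delta$, any $N \geq q^{1/4-\delta}$ consecutive integers include $(1+o(1)) N |C|/q$ members of each coset $C$ of the $s$-th powers in $(\Z/q\Z)^{*}$, uniformly in $C$ and in the interval. In particular, the gaps between consecutive squares modulo $q$ are $O_\delta(q^{1/4-\delta})$ for $q \notin \cE_\delta$.
\end{cor}

The set $\cE_\delta$ is explicit, and is defined by the factorization of $q$ alone. Recall that the squarefull part of $q$ is the product of the prime powers $\ell^a \,\|\, q$ with $a \geq 2$.

\begin{defi}\label{def_Adm}
Let $0<\alpha \leq \frac1{50}$. A positive integer $q$ is \emph{$\alpha$-admissible} if there is a real number $Y$, with $q^{\alpha} \leq Y \leq q^{1/50}$, such that $q$ has at least three distinct prime factors in $(Y, Y^{9/8}]$ and the squarefull part of $q$ is at most $Y$.
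\end{defi}

\noindent We will see in Lemma \ref{lem_Density} that few integers fail to be $\alpha$-admissible when $\alpha$ is small. So Theorem \ref{thm_Main} comes down to a statement about individual moduli.

\begin{theorem}\label{thm_Adm}
Let $q$ be $\alpha$-admissible and let $\chi$ be a non-principal character modulo $q$. For all $M$ and all $N \geq q^{1/4-\alpha/8}$,
\begin{equation*}
S_\chi(M,N) \ll_\alpha N q^{-10^{-9}\alpha^2}.
\end{equation*}
\end{theorem}

\noindent This in turn follows from our extension of Burgess's theorem. The factors $m_i$ below need not be cubefree or coprime to one another, and the proof allows a polynomial phase at no extra cost in the range.

\begin{theorem}\label{thm_General}
Let $k, d \geq 0$ be integers, let $0<\varepsilon \leq \frac12$ and let $P \geq 1$. Suppose that $m_1, \dotsc, m_k \leq P$ are positive integers and that $R$ is cubefree and coprime to $m_1 \dotsm m_k$. Let $\chi = \psi\rho$, where $\psi$ is any character modulo $m_1 \dotsm m_k$ and $\rho$ is a primitive character modulo $R$. If
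\begin{equation}\label{for_Range}
N \geq R^{\varepsilon} \max\bigl(P, \; P^{1/2}R^{1/4}\bigr),
\end{equation}
then, for all $M$ and all $g \in \R[x]$ of degree at most $d$,
\begin{equation*}
\sum_{M<n \leq M+N} \chi(n) \, e(g(n)) \ll_{k,d,\varepsilon} N R^{-\eta},
\qquad \text{where } \eta := \frac{\varepsilon^2}{40 \cdot 4^{\max(k,\,d+1)}}.
\end{equation*}
\end{theorem}

\noindent Thus the factor $(m_1 \dotsm m_k)^{1/4}$ in Burgess's range is replaced by $P^{1/2}$. For example, if $R$ is a prime of size $q^{9/10}$ and the rest of $q$ is a product of ten factors of size $q^{1/100}$, then primitive characters modulo $q$ have cancellation on all intervals of length $q^{23/100+\varepsilon}$. When $k=0$, $P=1$ and $R$ is prime, we recover the range for mixed sums obtained by Enflo \cite{E}, Chang \cite{Ch1}, and Heath-Brown and Pierce \cite{HP}.

Two auxiliary results go into Theorem \ref{thm_General}. Call a function on $\Z^k$ \emph{cylindrical} if it can be written as $G_1 \dotsm G_k$, where $|G_i| \leq 1$ and $G_i$ does not depend on the $i$-th variable.

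\begin{theorem}\label{thm_Cyl}
Let $k \geq 1$, let $\psi$ be a character modulo $m_1 \dotsm m_k$, and let $g \in \R[x]$ have degree less than $k$. For every integer $x$, the function
\begin{equation*}
(y_1, \dotsc, y_k) \mapsto \psi\Bigl(x+\sum_{i=1}^k m_i y_i\Bigr) \, e\Bigl(g\Bigl(x+\sum_{i=1}^k m_i y_i\Bigr)\Bigr)
\end{equation*}
is cylindrical.
\end{theorem}

\begin{theorem}\label{thm_Moment}
Let $\rho$ be a primitive character to a cubefree modulus $R$. Let $v_0, \dotsc, v_{s-1}$ be integers, let $\rho_0, \dotsc, \rho_{s-1} \in \{\rho, \overline{\rho}\}$, and put $F(x) := \prod_{j} \rho_j(x+v_j)$. Let $D$ be the product of the primes which divide both $R$ and $\prod_{j \geq 1}(v_j-v_0)$. If $U$ and $r$ are positive integers with $U^r \geq R$, then, for every $\varepsilon>0$,
\begin{equation*}
\sum_{\lambda \bmod R} \, \Bigl| \frac1U \sum_{b=1}^{U} F(\lambda+b) \Bigr|^{2r} \ll_{r,s,\varepsilon} D \, R^{1/2+\varepsilon}.
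\end{equation*}
\end{theorem}

Theorem \ref{thm_Cyl} puts into one statement the properties of characters which underlie the methods of \cite{GR, HB, Po}. Theorem \ref{thm_Moment} extends Burgess's moment estimate, which is the case $s=1$.


\section{Preliminaries}\label{sec_Prelim}

The letter $\ell$ always denotes a prime. As usual, $\omega(n)$ and $\tau(n)$ count the distinct prime factors and the divisors of $n$. We write $[U] := \{1, \dotsc, U\}$, we use $\E$ for the average over a finite set, and we let $\cC$ denote complex conjugation. A factor $R^{o(1)}$ in an upper bound means that the bound holds with $R^{\varepsilon'}$ in its place for every $\varepsilon'>0$, the implied constant then depending also on $\varepsilon'$. We will often use that $\tau(R)$, $R/\varphi(R)$ and $K^{\omega(R)}$, for fixed $K$, are all $\ll R^{o(1)}$.

\subsection{Complete Character Sums}
We use Weil's bound in the following form.

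\begin{theorem}[Weil, see {\cite[Theorem 11.23]{IK}}]\label{thm_Weil}
Let $\rho$ be a character of order $n>1$ modulo $\ell$. Suppose that $f \in \mathbb{F}_\ell[x]$ has at most $t$ distinct roots in $\overline{\mathbb{F}}_\ell$ and is not a constant multiple of an $n$-th power. Then
\begin{equation*}
\Bigl| \sum_{x \bmod \ell} \rho(f(x)) \Bigr| \leq (t-1) \, \ell^{1/2}.
\end{equation*}
\end{theorem}

\begin{lemma}\label{lem_Complete}
Let $\rho$ be a primitive character modulo $\ell^a$, where $a \in \{1,2\}$, and let $\rho_1, \dotsc, \rho_t \in \{\rho, \overline{\rho}\}$. If $c_1, \dotsc, c_t$ are integers with $c_1 \not\equiv c_j \pmod{\ell}$ for all $j>1$, then
\begin{equation*}
\Bigl| \sum_{x \bmod \ell^a} \, \prod_{j=1}^{t} \rho_j(x+c_j) \Bigr| \leq t \, \ell^{a/2}.
\end{equation*}
\end{lemma}

\begin{proof}
First let $a=1$, and let $n>1$ be the order of $\rho$. The summand is $\rho(f(x))$, where $f(x) = \prod_j (x+c_j)^{e_j}$ with $e_j \in \{1, n-1\}$. The root $-c_1$ has multiplicity $e_1$, which is not divisible by $n$. So Theorem \ref{thm_Weil} applies.

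Now let $a=2$. Put $e_j=1$ if $\rho_j=\rho$ and $e_j=-1$ otherwise, and let $f(x) = \prod_j (x+c_j)^{e_j}$. Write $x=y+\ell z$ with $0 \leq y,z<\ell$. Only those $y$ for which every $y+c_j$ is prime to $\ell$ contribute, and for these
\begin{equation*}
f(y+\ell z) \equiv f(y) \bigl(1+\ell z L(y)\bigr) \pmod{\ell^2},
\qquad L(y) := \sum_{j=1}^t \frac{e_j}{y+c_j}.
\end{equation*}
Since $\rho$ is primitive, $z \mapsto \rho(1+\ell z)$ is a non-trivial additive character modulo $\ell$. Hence the sum over $z$ vanishes unless $L(y) \equiv 0 \pmod \ell$, in which case it has absolute value $\ell$. As a rational function over $\mathbb{F}_\ell$, $L$ has a pole at $-c_1$. It is therefore non-zero, and has at most $t-1$ zeros.
\end{proof}

\subsection{The Box Inequality}
We carry out van der Corput's differencing by means of the following standard inequality from the theory of Gowers norms (see \cite[Appendix B]{GT}).

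\begin{lemma}\label{lem_Box}
Let $k \geq 1$, let $F: \Z^k \to \C$ and let $G$ be cylindrical. Then
\begin{equation*}
\Bigl| \E_{\bh \in [U]^k} F(\bh) G(\bh) \Bigr|^{2^k}
\leq
\E_{\bh^0, \bh^1 \in [U]^k} \; \prod_{w \in \{0,1\}^k} \cC^{|w|} F(h_1^{w_1}, \dotsc, h_k^{w_k}),
\end{equation*}
where $|w| := w_1+\dotsb+w_k$.
\end{lemma}

\begin{proof}
If $k=1$ then $G$ is a constant of absolute value at most one and the right-hand side is $|\E F|^2$. Let $k>1$, and write $G=G_1 \dotsm G_k$ and $\bh=(\bh',h_k)$. As $G_k$ depends only on $\bh'$, the Cauchy--Schwarz inequality in $\bh'$ gives
\begin{equation*}
\Bigl| \E_{\bh} F G \Bigr|^2 \leq \E_{h_k^0, h_k^1} \Bigl| \E_{\bh'} F'(\bh') \prod_{i<k} G_i'(\bh') \Bigr|,
\end{equation*}
where $F'(\bh') := F(\bh',h_k^0) \overline{F(\bh',h_k^1)}$ and the $G_i'$ are defined in the same way. The product of the $G_i'$ is cylindrical in $k-1$ variables. We raise both sides to the power $2^{k-1}$ and apply H\"older's inequality and induction.
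\end{proof}

\subsection{Prime Factors of a Random Integer}
Divisibility by small primes is described by the model of Kubilius. We quote it with an error term due to Tenenbaum.

\begin{theorem}[Kubilius, Tenenbaum \cite{T}]\label{thm_Kubilius}
Let $2 \leq y \leq X$ and put $u = \log X/\log y$. Let $q$ be chosen uniformly from the positive integers up to $X$, and let $Z_\ell$, for $\ell \leq y$, be independent random variables with values in $\{0,1\}$ and mean $1/\ell$. Then the total variation distance between the distributions of $(\mathbf{1}_{\ell \mid q})_{\ell \leq y}$ and $(Z_\ell)_{\ell \leq y}$ is $O(u^{-u}+X^{-1/2})$.
\end{theorem}

\begin{lemma}\label{lem_Density}
There is an absolute constant $c>0$ such that the integers which are not $\alpha$-admissible have upper density $O(\alpha^c)$.
\end{lemma}

\begin{proof}
We may assume that $\alpha \leq 10^{-4}$. Let $J$ be the largest integer with $(9/8)^J \leq \alpha^{-1/2}$, so that $J \gg \log(1/\alpha)$. For large $X$ put $Y_j := X^{\alpha(9/8)^j}$, for $0 \leq j \leq J$. If $X^{1/2}<q \leq X$ then
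\begin{equation*}
q^{\alpha} \leq Y_j \leq X^{\sqrt{\alpha}} \leq X^{1/100} \leq q^{1/50}.
\end{equation*}
There are $O(x^{1/2})$ squarefull numbers up to $x$, so only $O(X^{1-\alpha/2})$ integers $q \leq X$ have squarefull part greater than $Y_0$. Thus, with $o(X)$ exceptions, an integer $q \leq X$ which is not $\alpha$-admissible has at most two distinct prime factors in each of the intervals $(Y_j, Y_{j+1}]$, $0 \leq j<J$.

By Mertens' theorem, the sum of $1/\ell$ over any one of these intervals tends to $\log(9/8)$ as $X \to \infty$. So the corresponding sum of the $Z_\ell$ converges in distribution to a Poisson variable with this mean. Let $p_0<1$ be the probability that such a variable is at most two. The $J$ sums are independent. Applying Theorem \ref{thm_Kubilius} with $y=X^{\sqrt\alpha}$ and $u=\alpha^{-1/2}$, we find that the upper density in question is at most $p_0^J+O(u^{-u})$, which is $O(\alpha^c)$.
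\end{proof}


\section{Burgess's Method}\label{sec_Burgess}

We recall Burgess's argument in the form given by Friedlander and Iwaniec \cite{FI} (see also \cite[Chapter 12]{IK}). Let $\rho$ be a primitive character to a cubefree modulus $R$. A sum of length $N$ changes little when $n$ is replaced by $n+ab$, with $a \leq A$ and $b \leq U$, provided that $AU$ is small compared to $N$. If $a$ is prime to $R$, with inverse $\overline{a}$, then
\begin{equation*}
\rho(n+ab) = \rho(a) \, \rho(n\overline{a}+b).
\end{equation*}
So a large sum of length $N$ produces large sums of length $U$ starting at many of the residues $n\overline{a}$. By the moment estimate, there are not many more than $R^{1/2}$ such starting points. On the other hand, the following standard lemma shows that the $AN$ residues $n\overline{a}$ seldom coincide. Taking $A$ almost as large as $N$ leads to the condition $N^2>R^{1/2}$.

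\begin{lemma}\label{lem_Collisions}
Let $1 \leq A \leq N$, let $\cA$ be the set of $a \in [A]$ prime to $R$, and let $I$ be a set of $N$ consecutive integers. The number of solutions of
\begin{equation*}
n_1 a_2 \equiv n_2 a_1 \pmod R, \qquad a_1,a_2 \in \cA, \quad n_1,n_2 \in I,
\end{equation*}
is $O(AN \log (2A)+A^2N^2/R)$.
\end{lemma}

\begin{proof}
Fix $a_1$ and $a_2$. Write $a_i = c a_i'$ with $c=\gcd(a_1,a_2)$, and put $a^*=\max(a_1',a_2')$. As $c$ is prime to $R$, the integer $n_1a_2'-n_2a_1'$ is a multiple of $R$. It lies in an interval of length $2Na^*$, so it takes at most $1+2Na^*/R$ values. Two pairs $(n_1,n_2)$ giving the same value differ by a multiple of $(a_1',a_2')$, so each value occurs at most $1+N/a^* \leq 2N/a^*$ times. This gives at most $2N/a^*+4N^2/R$ solutions. Finally, at most $2a^*$ pairs $(a_1,a_2)$ correspond to given $c$ and $a^*$, and there are $O(A \log (2A))$ choices with $ca^* \leq A$.
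\end{proof}

Now let $\chi=\psi\rho$ be as in Theorem \ref{thm_General}. We will use the shifts
\begin{equation}\label{for_Shift}
n \mapsto n+a(b+h_1m_1+\dotsb+h_km_k),
\end{equation}
with $b$ and all the $h_i$ small. The averages over the $h_i$ eliminate $\psi$, and replace $\rho$ by a product of $2^k$ translates of $\rho$ and $\overline{\rho}$. Such a product is not multiplicative, so Burgess's method cannot simply be applied after differencing. In (\ref{for_Shift}), however, the differences are themselves multiples of $a$. Dividing by $a$ leaves a product which is the same for every $a$, and the rest of the argument takes place modulo $R$ alone.

The cost is that $A$ must be smaller than $N/P$, so the condition becomes $N^2/P>R^{1/2}$. We pay this cost only once, however many factors $m_i$ there are. The use of differencing within Burgess's method goes back to Enflo \cite{E}, who applied Weyl differencing to remove a polynomial phase.


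\section{Proofs}\label{sec_Proofs}

We start with the two auxiliary results.

\begin{proof}[Proof of Theorem \ref{thm_Cyl}]
A product of cylindrical functions is cylindrical, and so is any function bounded by one which omits a variable. Every monomial of $g(x+\sum m_iy_i)$ has degree less than $k$, and hence omits one of the $y_i$. This deals with the exponential factor.

By the Chinese remainder theorem, it remains to treat the component $\psi_\ell$ of $\psi$ modulo $\ell^a$, where $\ell^a \,\|\, m_1 \dotsm m_k$ and $a \geq 1$. Let $I$ be the non-empty set of indices $i$ with $\ell \mid m_i$. For $J \subseteq I$ put
\begin{equation*}
z := x+\sum_{i \notin I} m_iy_i, \qquad z_J := z+\sum_{i \in J} m_iy_i.
\end{equation*}
We claim that
\begin{equation}\label{for_Cube}
\psi_\ell(z_I) = \prod_{J \subsetneq I} \cC^{|I \setminus J|+1} \psi_\ell(z_J).
\end{equation}
Each factor on the right omits a variable, so this will finish the proof.

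If $\ell \mid z$, then both sides of (\ref{for_Cube}) are zero. Suppose that $\ell \nmid z$. The power series
\begin{equation*}
\Phi := \prod_{J \subseteq I} \Bigl(1+\sum_{i \in J} t_i\Bigr)^{(-1)^{|I \setminus J|}} \in \Z[[t_i : i \in I]]
\end{equation*}
becomes $1$ when any one $t_i$ is set to zero, because the factors then cancel in pairs. Hence $\Phi-1$ is divisible by $\prod_{i \in I} t_i$. We substitute $t_i = m_iy_i/z \in \ell\Z_\ell$. The exponents in $\Phi$ sum to zero and $\ell^a$ divides $\prod_{i \in I} m_i$, so we obtain
\begin{equation*}
\prod_{J \subseteq I} z_J^{(-1)^{|I \setminus J|}} \equiv 1 \pmod{\ell^a}.
\end{equation*}
Applying $\psi_\ell$ gives (\ref{for_Cube}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Moment}]
Implied constants in this proof may depend on $r$ and $s$. On expanding the power, the sum to be estimated becomes
\begin{equation*}
\E_{\bb \in [U]^{2r}} \Sigma(\bb), \qquad \text{where} \quad
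\Sigma(\bb) := \sum_{\lambda \bmod R} \; \prod_{j=1}^{2r} \cC^{j} F(\lambda+b_j).
\end{equation*}
Let $V$ be the set of all differences $v_i-v_j$. For each prime $\ell \mid R$, form a graph on $\{1, \dotsc, 2r\}$ by joining distinct $i$ and $j$ when $b_i-b_j$ is congruent modulo $\ell$ to an element of $V$. Let $\Delta(\bb)$ be the product of the primes $\ell \mid R$ whose graph has no isolated vertex.

By the Chinese remainder theorem, $\Sigma(\bb)$ is a product of complete sums to the moduli $\ell^a \,\|\, R$, and the corresponding components of $\rho$ are primitive. Suppose that $\ell \nmid D\Delta(\bb)$, and let $j$ be an isolated vertex of its graph. Then $b_j+v_0$ is incongruent modulo $\ell$ to each of the other $2rs-1$ shifts which occur in $\Sigma(\bb)$. So, by Lemma \ref{lem_Complete}, the sum modulo $\ell^a$ has absolute value at most $2rs \, \ell^{a/2}$. For the remaining primes we use the trivial bound $\ell^a \leq \ell \cdot \ell^{a/2}$. Therefore
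\begin{equation}\label{for_Sigma}
|\Sigma(\bb)| \leq (2rs)^{\omega(R)} R^{1/2} D \, \Delta(\bb).
\end{equation}
It now suffices to show that, for each squarefree divisor $\Delta$ of $R$,
\begin{equation}\label{for_Prob}
\frac{1}{U^{2r}} \, \#\bigl\{ \bb \in [U]^{2r} : \Delta(\bb)=\Delta \bigr\} \ll \frac{R^{o(1)}}{\Delta}.
\end{equation}
Indeed, summing over $\Delta$ then gives $\E_{\bb} \Delta(\bb) \ll R^{o(1)}$, and the theorem follows from (\ref{for_Sigma}).

We may assume that $\Delta>1$. Let $V'$ be the set of sums of at most $2r$ elements of $V$, so that $|V'| \ll 1$. Suppose that $\Delta(\bb)=\Delta$ and let $\ell \mid \Delta$. The graph of $\ell$ has at most $r$ connected components. We can therefore choose a set $J_\ell$ of exactly $r$ vertices, none of which is the least in its component. For each $j \in J_\ell$ there are $i<j$ and $v \in V'$ with
\begin{equation}\label{for_Link}
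b_j \equiv b_i+v \pmod \ell.
\end{equation}
For each $\ell$ there are $O(1)$ possibilities for $J_\ell$ and the accompanying pairs $(i,v)$. So there are $\ll R^{o(1)}$ possibilities in all. We fix one of them, and count the $\bb$ which satisfy all the congruences (\ref{for_Link}).

Let $\Delta_j$ be the product of the primes $\ell \mid \Delta$ with $j \in J_\ell$. Then $\Delta_j \leq \Delta$ and $\prod_j \Delta_j = \Delta^r$. Once $b_1, \dotsc, b_{j-1}$ are given, $b_j$ is determined modulo $\Delta_j$. So the proportion of $\bb$ being counted is at most
\begin{equation*}
\prod_{j=1}^{2r} \Bigl( \frac1{\Delta_j}+\frac1U \Bigr) \leq 4^r \prod_{j=1}^{2r} \frac{1}{\min(\Delta_j,U)}.
\end{equation*}
Since $\Delta_j \leq R \leq U^r$, we have $\min(\Delta_j,U) \geq \Delta_j^{1/r}$. The last product is therefore at most $1/\Delta$, which proves (\ref{for_Prob}).
\end{proof}

Next we combine these results with Lemmas \ref{lem_Box} and \ref{lem_Collisions}.

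\begin{proof}[Proof of Theorem \ref{thm_General}]
By appending factors $m_i=1$ we may assume that $k \geq d+1$, which does not change $\eta$. Implied constants may depend on $k$ and $\varepsilon$, and we may assume that $R$ is large in terms of these. Put
\begin{equation*}
U := \lfloor R^{\varepsilon/4} \rfloor, \qquad
A := \Bigl\lfloor \frac{N}{PR^{\varepsilon/2}} \Bigr\rfloor, \qquad
r := \Bigl\lceil \frac{8}{\varepsilon} \Bigr\rceil.
\end{equation*}
Then $U^r \geq R$ and $r \leq 9/\varepsilon$. From (\ref{for_Range}) we also have
\begin{equation}\label{for_Sizes}
\tfrac12 R^{\varepsilon/2} \leq A \leq N, \qquad
AN \geq \frac{N^2}{2PR^{\varepsilon/2}} \geq R^{1/2+\varepsilon}.
\end{equation}
Let $I$ be the set of integers in $(M,M+N]$ and let $\cA$ be the set of $a \in [A]$ prime to $R$. By M\"obius inversion and (\ref{for_Sizes}),
\begin{equation}\label{for_SizeA}
|\cA| = A \, \frac{\varphi(R)}{R}+O(\tau(R)) \gg A \, \frac{\varphi(R)}{R}.
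\end{equation}

Write $f(n) := \chi(n)e(g(n))$. For $a \in \cA$, $b \in [U]$ and $\bh \in [U]^k$, the shift in (\ref{for_Shift}) has size at most $(k+1)AUP \ll NR^{-\varepsilon/4}$. Hence
\begin{equation}\label{for_W}
\frac1N \sum_{n \in I} f(n) = W+O(R^{-\varepsilon/4}),
\end{equation}
where
\begin{equation*}
W := \E_{n \in I} \; \E_{a \in \cA} \; \E_{b \in [U]} \; \E_{\bh \in [U]^k} f\Bigl(n+ab+a\sum_{i=1}^k h_im_i\Bigr).
\end{equation*}
Fix $n$, $a$ and $b$. Taking $x=n+ab$ and $y_i=ah_i$ in Theorem \ref{thm_Cyl}, we see that
\begin{equation*}
f\Bigl(n+ab+a\sum_{i} h_im_i\Bigr) = \rho(a) \, \rho\Bigl(n\overline{a}+b+\sum_{i} h_im_i\Bigr) \, G(\bh)
\end{equation*}
with $G$ cylindrical. For $\bu=(\bh^0,\bh^1) \in [U]^{2k}$ and $w \in \{0,1\}^k$, define
\begin{equation*}
v_w := \sum_{i=1}^k h_i^{w_i}m_i, \qquad
F_{\bu}(x) := \prod_{w \in \{0,1\}^k} \cC^{|w|} \rho(x+v_w), \qquad
T_{\bu}(\lambda) := \Bigl| \E_{b \in [U]} F_{\bu}(\lambda+b) \Bigr|.
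\end{equation*}
Let $\nu(\lambda)$ be the proportion of pairs $(n,a) \in I \times \cA$ with $n\overline{a} \equiv \lambda \pmod R$. H\"older's inequality and Lemma \ref{lem_Box} give
\begin{equation}\label{for_Wpower}
|W|^{2^k} \leq \E_{n,a,b} \; \E_{\bu} F_{\bu}(n\overline{a}+b)
\leq \E_{\bu} \sum_{\lambda \bmod R} \nu(\lambda) \, T_{\bu}(\lambda).
\end{equation}

Let $D(\bu)$ be the product of the primes which divide both $R$ and $\prod_{w \neq 0}(v_w-v_0)$. We split the average in (\ref{for_Wpower}) according to the size of $D(\bu)$.

Suppose first that $D(\bu)>R^{\varepsilon/2}$. Then, for some $w \neq 0$, the difference
\begin{equation*}
v_w-v_0 = \sum_{i \,:\, w_i=1} (h_i^1-h_i^0) \, m_i
\end{equation*}
is a multiple of a divisor $c$ of $R$ with $c>R^{\varepsilon/2^{k+1}}$. Choose $i$ with $w_i=1$. As $m_i$ is prime to $R$, this condition determines $h_i^1$ modulo $c$ in terms of the other coordinates of $\bu$. So, for given $w$ and $c$, it holds for a proportion at most $1/c+1/U$ of all $\bu$. We sum over $w$ and $c$, and use $T_{\bu} \leq 1$ and $k \geq 1$. The contribution of these $\bu$ to (\ref{for_Wpower}) is then
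\begin{equation}\label{for_Bad}
\ll \tau(R) \bigl( R^{-\varepsilon/2^{k+1}}+U^{-1} \bigr) \ll R^{-\varepsilon/2^{k+1}+o(1)}.
\end{equation}

Now suppose that $D(\bu) \leq R^{\varepsilon/2}$. By Theorem \ref{thm_Moment} with $s=2^k$,
\begin{equation*}
\sum_{\lambda} T_{\bu}(\lambda)^{2r} \ll R^{1/2+\varepsilon/2+o(1)}.
\end{equation*}
By Lemma \ref{lem_Collisions}, (\ref{for_Sizes}), (\ref{for_SizeA}) and the assumption $\varepsilon \leq \frac12$,
\begin{equation*}
\sum_{\lambda} \nu(\lambda)^2 \ll R^{o(1)} \Bigl( \frac{\log (2AN)}{AN}+\frac1R \Bigr) \ll R^{-1/2-\varepsilon+o(1)}.
\end{equation*}
Since $\sum_\lambda \nu(\lambda)=1$, the inequalities of H\"older and Cauchy--Schwarz now yield
\begin{equation}\label{for_Good}
\Bigl( \sum_{\lambda} \nu \, T_{\bu} \Bigr)^{2r}
\leq \Bigl( \sum_{\lambda} \nu \, T_{\bu}^{r} \Bigr)^{2}
\leq \sum_{\lambda} \nu^2 \sum_{\lambda} T_{\bu}^{2r}
\ll R^{-\varepsilon/2+o(1)}.
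\end{equation}

We insert (\ref{for_Bad}) and (\ref{for_Good}) in (\ref{for_Wpower}). As $\varepsilon/(4r) \geq \varepsilon^2/36$, we get
\begin{equation*}
|W|^{2^k} \ll R^{o(1)} \bigl( R^{-\varepsilon/2^{k+1}}+R^{-\varepsilon^2/36} \bigr).
\end{equation*}
Both $\varepsilon/2^{k+1}$ and $\varepsilon^2/36$ are strictly greater than $2^k\eta=\varepsilon^2/(40 \cdot 2^k)$. So $W \ll R^{-\eta}$, and the theorem follows from (\ref{for_W}).
\end{proof}

It remains to specialize Theorem \ref{thm_General} to admissible moduli, and to deduce Theorem \ref{thm_Main} and its corollary.

\begin{proof}[Proof of Theorem \ref{thm_Adm}]
Let $\chi$ be induced by the primitive character $\chi^*$ of conductor $q^*>1$. Then
\begin{equation*}
S_\chi(M,N) = \sum_{t \mid q} \mu(t) \chi^*(t) \sum_{M/t<n \leq (M+N)/t} \chi^*(n).
\end{equation*}
As $\tau(q) \ll q^{o(1)}$, it is enough to prove that
\begin{equation}\label{for_Primitive}
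S_{\chi^*}(M',N') \ll_\alpha N q^{-2 \cdot 10^{-9}\alpha^2}
\end{equation}
for all $M'$ and all $N' \leq N$. Put $N_0 := q^{1/4-5\alpha/32}$, so that $q^{1/5} \leq N_0 \leq Nq^{-\alpha/32}$. The sum in (\ref{for_Primitive}) has absolute value at most $\min(N',q^*)$. We may therefore assume that $N' \geq N_0$ and $q^*>q^{1/5}$.

Let $Y$ be as in Definition \ref{def_Adm} and put $P := Y^{9/8} \leq q^{9/400}$. Let $\ell_1, \ell_2, \ell_3$ be distinct prime factors of $q$ in $(Y,P]$, and let $q_0 \leq Y$ be the squarefull part of $q$. No $\ell_i$ divides $q_0$. So $q=\ell_1\ell_2\ell_3 \, q_0 \, q'$, where the five factors are pairwise coprime and $q'$ is squarefree. Define
\begin{equation*}
m_i := \gcd(q^*,\ell_i) \quad (1 \leq i \leq 3), \qquad m_4 := \gcd(q^*,q_0), \qquad R := \gcd(q^*,q').
\end{equation*}
Then $q^*=m_1m_2m_3m_4R$, each $m_i$ is at most $P$, and the component of $\chi^*$ modulo $R$ is primitive. Moreover,
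\begin{equation*}
q^{1/10} \leq q^{1/5}P^{-4} \leq R \leq qY^{-3}.
\end{equation*}
With $\varepsilon := \alpha/32$ it follows that
\begin{equation*}
R^{\varepsilon} \max\bigl(P, \; P^{1/2}R^{1/4}\bigr)
\leq q^{\alpha/32} \max\bigl(q^{9/400}, \; q^{1/4}Y^{-3/16}\bigr) \leq N_0.
\end{equation*}
So Theorem \ref{thm_General} applies, with $k=4$ and $d=0$, and gives $S_{\chi^*}(M',N') \ll_\alpha Nq^{-\eta/10}$. Here
\begin{equation*}
\frac{\eta}{10} = \frac{\alpha^2}{10 \cdot 32^2 \cdot 40 \cdot 4^4} > 2 \cdot 10^{-9}\alpha^2,
\end{equation*}
which proves (\ref{for_Primitive}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Main}]
Let $\cE_\delta$ be the set of positive integers which are not $8\delta$-admissible. The first assertion follows from Lemma \ref{lem_Density} and Theorem \ref{thm_Adm} with $\alpha=8\delta$.

For the second, fix $\delta$. Since $\xi(q) \to 0$, the first assertion shows that every sufficiently large $q \notin \cE_\delta$ has the required property. So the moduli which lack it have upper density $O(\delta^c)$. As $\delta$ is arbitrary, they have density zero.
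\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_Gaps}]
Let $X_s$ be the group of characters modulo $q$ whose $s$-th power is principal. Then $|X_s| = \varphi(q)/|C| \leq 2s^{\omega(q)}$. The principal character has sum $N\varphi(q)/q+O(\tau(q))$ over the interval. By orthogonality and Theorem \ref{thm_Main}, the number of integers in $(M,M+N]$ which belong to $C$ is
\begin{equation*}
\frac{1}{|X_s|} \sum_{\chi \in X_s} \overline{\chi}(C) \, S_\chi(M,N)
= \frac{N|C|}{q}+O_\delta\bigl(\tau(q)+Nq^{-10^{-8}\delta^2}\bigr).
\end{equation*}
Since $q/|C| \ll_s q^{o(1)}$, the first term dominates.
\end{proof}


\section{Concluding Remarks}\label{sec_cr}

Our results give no new range for prime moduli, or for products of two primes, and so they do not prove Conjecture $C_4$ for every $q$. The prime case also explains why the exponent in Theorem \ref{thm_Main} depends on the density of the exceptional set. Suppose that, for fixed $\delta, \eta \in (0,\frac14)$, the bound $S_\chi(M,N) \ll Nq^{-\eta}$ held for all non-principal $\chi$, all $M$ and all $N \geq q^{1/4-\delta}$, for a set of $q$ of density one. Take $0<\theta<\min(\delta,\eta)$. The integers $q=mp$, with $p$ prime and $m \leq q^{\theta}$, have positive density, so infinitely many of them would lie in this set. For a non-principal character $\rho$ modulo such a prime $p$, averaging $\psi\rho$ over the characters $\psi$ modulo $m$ isolates the terms $\rho(1+mx)=\rho(m)\rho(x+\overline{m})$. This would give $S_\rho(M,N) \ll Nq^{\theta-\eta}$ for all $M$ and all $N \geq q^{1/4-\delta}$. An exponent independent of the exceptional set would thus improve Burgess's range for infinitely many prime moduli, and we know of no way to do this.


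\end{document}
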